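# The multiplicity-one conjecture for the planar network flow: a counterexample and a sharp replacement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the multiplicity-one conjecture for the motion by curvature of planar networks. An embedded network with six triple junctions develops, at its first singular time, a tangent flow with two rays of multiplicity two. A variant disproves the Type I conjecture. We then show that double rays are the only possible failure. In particular, static tangent flows have multiplicity one, which proves the conjecture stated by Ilmanen, Neves and Schulze. Finally, standard transitions cannot accumulate while the areas of the faces stay bounded below, so a tree undergoes only finitely many of them.

## 1. Introduction

A *regular network* is a finite connected embedded graph with smooth edges in the closure of a bounded, smooth, strictly convex domain $\Omega\subset\mathbb R^2$. Its vertices are *junctions*, where three edges meet at angles $2\pi/3$, and *endpoints* on $\partial\Omega$, of which there may be none. Its *faces* are the bounded components of its complement in $\mathbb R^2$. In a *regular flow* $\Gamma_t$, the endpoints are fixed and the edges move with normal velocity equal to the curvature vector $\vec k$.

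For a flow on $[0,T)$ with $T<\infty$ and a point $x_0$, put
$$\tilde\Gamma_\sigma=\frac{\Gamma_t-x_0}{\sqrt{T-t}},\qquad \sigma=-\log(T-t).$$
A *blow-up* is a nonzero limit $\Sigma$ of the length measures of $\tilde\Gamma_{\sigma_j}$, with $\sigma_j\to\infty$. The tangent flow $\sqrt{-t}\,\Sigma$ is static when $\Sigma$ is a cone.

The basic cones are the line, the *standard triod* (three half-lines at equal angles) and the *standard cross* (two lines at angle $\pi/3$). The *standard lens* is the unique self-similarly shrinking network made of two symmetric convex arcs and two rays on their axis [S].

### Previous results

Ilmanen, Neves and Schulze [INS] showed how to restart the flow from a non-regular network. They were motivated by the conjecture that no tangent flow is a static line of higher multiplicity. Much of the later theory is conditional on a stronger statement.

> **Multiplicity-one conjecture (M1).** Every blow-up has multiplicity one.

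The survey [MNPS] calls this "maybe the main open problem in the subject". It was known for networks with at most two junctions [MNP1], and for trees whose junctions stay apart from each other and from the endpoints [MNPS]. Bamler and Kleiner [BK] proved its analogue for embedded surfaces in $\mathbb R^3$. Chang and Lue [CL] found degenerate shrinkers with multiple edges, but no flow was known to produce one.

Two related problems from [MNPS] are the Type I conjecture, $\max k^2\le K/(T-t)$, and the possible accumulation of singular times. Accumulation was open even for trees and even assuming M1 [MNP2]. It had been excluded for symmetric networks with two junctions [NS].

### New results

**Theorem A.** *There are two regular flows in a disc whose unique blow-up at the origin, at the first singular time $T$, is the sum of the standard lens and its axis. The two rays of this blow-up have multiplicity two.*

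*(I) The first flow has six junctions. At time $T$ it consists of the curves $y=\pm u_T(|x|)$, where $0<u_T(x)\le Kx^{101/100}$ for $x>0$.*

*(II) The second flow has eight junctions and satisfies*
$$\limsup_{t\to T}\,(T-t)^{101/201}\max_{\Gamma_t}|k|>0 .$$

Thus M1 and the Type I conjecture are both false. The first flow also forms cusps, to which the restarting theorem of [INS] does not apply.

**Theorem B.** *Let $\Sigma$ be a blow-up of a regular flow. (At an endpoint, first double the flow by reflection through that point.)*

*(i) If $\Sigma$ is a cone, it is a line, a standard triod or a standard cross, with multiplicity one.*

*(ii) Otherwise the area of some face tends to zero. Every bounded edge of $\Sigma$ has multiplicity one. Every unbounded edge is a ray $\{r\omega:r>a\}$, with $|\omega|=1$ and $a>0$, of multiplicity at most two.*

*Consequently, M1 holds whenever no face collapses, and in particular for trees. At any finite singular time, the length of some edge has lower limit zero.*

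Theorem A shows that the bound in (ii) is attained. The proof of Theorem B is local apart from the area law for faces, so it also covers the networks with unbounded ends considered in [INS].

A *standard transition* at $(x_0,t_0)$ is the following event. One edge shrinks to $x_0$ with bounded curvature, leaving four curves tangent to a standard cross. The flow is then restarted as in [INS]: the four-point splits into two junctions joined by an edge of length at least $c\sqrt{t-t_0}$. A *flow with transitions* on $[0,T)$ is regular except for finitely many standard transitions in each compact time interval.

**Theorem C.** *A flow with transitions on $[0,T)$ has only finitely many transitions if $T=\infty$, or if the areas of its faces are bounded below.*

*In particular, the flow of any regular tree undergoes finitely many standard transitions. After them it either stays regular for all time or ends when a boundary edge shrinks to its endpoint.*

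### Method

The area in a thin gap between two sheets approximately solves the heat equation, with a Dirichlet condition at the closed end of the gap. Suppose that end lies at $x=a\sqrt{T-t}$. The borderline solution $x^2-2(T-t)$ suggests that the rescaled gap opens if $a<\sqrt2$ and closes if $a>\sqrt2$. For cones $a=0$, whereas for the lens $a>\sqrt2$.

Linearizing the separation of sheets is a familiar idea for surfaces [LW, BK]. We also use the angle function of [INS] and a version of Hättenschweiler's lemma from [INS, §8]. Section 6 follows the general blow-up scheme for decay estimates, used for a single junction in [TW].

## 2. Preliminaries

Unmarked integrals are over the network with respect to length, and double integrals include time. We write $P((x,t),r)=B_r(x)\times(t-r^2,t+r^2)$, and $K$ denotes a varying constant. *Length ratios at most $D$* means that the length in each disc of radius $r$ is at most $Dr$.

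Near an endpoint $x_0$, the union $\Gamma_t\cup(2x_0-\Gamma_t)$ is a flow without endpoints. Indeed, strict convexity keeps the two copies otherwise disjoint, and odd reflection preserves the graphical flow equation. We always make this replacement there.

Across a restart, the flow is continuous as a varifold and smooth away from the vertices, and the number of junctions is unchanged [INS, Theorem 1.1 and Remarks 1.2].

Call a continuous function $f$ on the flow *caloric* if $\partial_tf=\partial_s^2f$ under normal motion and its three outgoing derivatives sum to zero at every junction. The coordinate functions are caloric. So is the tangent angle $\theta$, taken modulo $\pi/3$, and $\partial_s\theta=k$ [INS, §3]. For caloric $f$ and a test function $\phi$, the junction terms cancel on integration by parts, giving
$$\frac d{dt}\int F(f)\phi=\int F(f)\big(\phi_t+\nabla\phi\cdot\vec k-\phi k^2\big)-\partial_sF(f)\,\partial_s\phi-F''(f)(\partial_sf)^2\phi. \tag{1}$$
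In integrated form this holds across transitions. Taking $F=1$ gives the following observation.

**(F0)** If a sequence of flows has bounded length and $\iint k^2\to0$ in a cylinder, then any two sequences of time slices have the same limits as measures there.

We also use these known facts.

**(F1)** A regular network has a unique maximal regular flow, continuous in $C^1$ at $t=0$ and smooth for $t>0$. It stays embedded and meets $\partial\Omega$ only at its endpoints. It extends past any finite time up to which the curvature is bounded and the edge lengths are bounded below [MNT, GMP, MNPS].

**(F2)** Identity (1) gives Huisken's monotonicity formula, with its usual consequences [E], [INS, §8], [MNPS].

- Length ratios are bounded uniformly in time.
- Gaussian density is at least one on the flow, and is upper semicontinuous under convergence of flows. Hence converging flows eventually avoid compact sets outside the support of their limit (*clearing out*).
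- Every sequence $\sigma_j\to\infty$ has a subsequence along which $\tilde\Gamma_{\sigma_j+\sigma}$ converges, locally uniformly in $\sigma$, to a limit independent of $\sigma$. The normal velocity $\vec k+x^\perp/2$ tends to zero locally in space-time $L^2$.

**(F3)** Smooth proper curve shortening flows that converge as measures to a static line of multiplicity one converge smoothly in the interior [W].

**(F4)** If a regular flow has Gaussian density at most $3/2$ at $(x_0,T)$, then near that point its curvature is bounded and its edge lengths are bounded below [INS, Theorem 1.3 and Remarks 1.4].

**(F5)** In a regular flow, the area of each face changes at a constant rate, equal to $(n-6)\pi/3$ for an $n$-gon (the von Neumann–Mullins law). An affine function that is positive on $[0,T)$ is at least a positive multiple of $T-t$. Hence all faces of $\tilde\Gamma_\sigma$ have area at least some $c_0>0$.

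## 3. Two compactness lemmas

For $\kappa\in\{0,\frac12\}$, call the solutions of $\vec k+\kappa x^\perp=0$ *geodesics*. They are the geodesics of the metric $e^{-\kappa|x|^2}|dx|^2$.

**Lemma 1.** *Let $\Gamma_j$ be regular networks without endpoints in an open set, with at most $N$ junctions and locally uniformly bounded length. Suppose $\vec k+\kappa x^\perp\to0$ in $L^2_{\rm loc}$. Then a subsequence converges to a limit $\Sigma$ with the following structure. Call the limits of junctions* vertices.

*(a) Near a point that is not a vertex, $\Sigma$ is an embedded geodesic of some multiplicity $m$, and $\Gamma_j$ consists of $m$ disjoint graphs (*sheets*) converging in $C^1$.*

*(b) In a small disc about a vertex $z$, $\Gamma_j$ consists of one connected graph shrinking to $z$ (the* core*) and of* legs *attached to it. The legs converge in $C^1$ to geodesics issuing from $z$. Their limiting directions differ by multiples of $\pi/3$, sum to zero, and do not all lie on one line.*

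*Proof.* The local $L^2$ curvature bound makes the unit tangents uniformly Hölder along edges. The bounds on length and on $N$ leave boundedly many arcs near any compact set. Along a subsequence, each arc converges in $C^1$ to a geodesic, or shrinks to a point with a limiting direction. Tangent geodesics coincide, and disjoint curves cannot converge in $C^1$ to curves that cross transversally. This proves (a).

At $z$, take a maximal connected union of junctions and edges shrinking to $z$. Its limiting directions differ by multiples of $\pi/3$. Summing the angle conditions at its junctions shows that the directions of its legs sum to zero.

Given a unit vector $v$, consider the junction of this cluster with largest $x\cdot v$. Some edge leaves it within angle $\pi/3$ of $v$, and by maximality this edge is a leg. So consecutive legs make limiting angles at most $2\pi/3$, and they do not all lie on a line.

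A second such cluster with its legs, or a sheet whose limit passes through $z$, would have to lie in one sector between consecutive legs. Neither fits in an angle of $2\pi/3$. This proves (b). ∎

The next lemma controls all times, not only almost all, and allows any multiplicity.

**Lemma 2.** *Consider a sequence of flows with transitions in an open cylinder, without endpoints, with at most $N$ junctions and length ratios at most $D$. Suppose that $E_j=\iint k^2\to0$ and that the slices converge to a fixed line $\ell$ of multiplicity $m$. Then, locally in space and time and for large $j$, the flow consists of $m$ disjoint graphs converging smoothly to $\ell$.*

*Proof.* After scaling, we work near the center of $B_{10}\times(-20,20)$, with $\ell$ the first axis. Put $\epsilon_j=\sqrt{E_j}+1/j$. Transition points count as junction points.

*Step 1: the junctions lie in a small set.* We claim that, for large $j$, each junction point $X\in B_4\times[-2,2]$ has a radius $r\le4$ with
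$$\iint_{P(X,r)}k^2>\epsilon_jr .$$
Suppose this fails at $X_j=(x_j,t_j)$ for infinitely many $j$. Then for each $r\le1$ there is a time $t\in(t_j-r^2,t_j)$ with
$$r\int_{\Gamma_t\cap B_{4r}(x_j)}k^2\le4\epsilon_j .$$
Call $r$ *branched* if at some such time there is a junction in $B_r(x_j)$.

All sufficiently small $r$ are branched, because the curvature is bounded just before $t_j$. By (F0) and Lemma 1(b), the radius $1$ is not branched for large $j$. So some dyadic $r_j\le1/2$ is branched while $2r_j$ is not.

Dilate parabolically by $1/r_j$ about $X_j$. We obtain two sequences of slices with $\int_{B_4}k^2\to0$. The first has a junction in $B_1$, and the second has none in $B_2$. By (F0) they have the same limit, contradicting Lemma 1. This proves the claim.

By Vitali's covering lemma, these junction points are covered by cylinders $P((x_i,t_i),5r_i)$ with
$$\sum_i r_i\le E_j/\epsilon_j\to0 .$$

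*Step 2: most material points survive.* Choose $t_0\in(-2,-1)$ with $\int k^2\le E_j$. By Lemma 1, the network in $B_4$ at time $t_0$ consists of $m$ sheets.

Move its points in $B_3$ by $\dot z=\vec k$ until time $2$. Stop a point if it meets a junction, or if $\int k^2dt$ along its path reaches $\epsilon_j$. Until it stops,
$$|z(t)-z(t')|\le\sqrt{\epsilon_j|t-t'|},$$
and its length element has been multiplied by $\exp(-\int k^2dt)\ge\frac12$.

The points stopped for the second reason therefore have initial length at most $2E_j/\epsilon_j$. A point stopped at a junction in the $i$-th cylinder lies in $B_{6r_i}(x_i)$ at time $\max(t_0,t_i-25r_i^2)$. Such points have initial length at most $12Dr_i$. So the total length of the stopped points tends to zero.

*Step 3: conclusion.* On each sheet choose two surviving points, within $o(1)$ of $(-2,0)$ and $(2,0)$. The arc between them stays in the interior of an edge, since a junction could enter it only through its ends. Its length does not increase, and its ends move by $o(1)$.

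Hence each of these $m$ disjoint arcs converges to the segment with multiplicity one, at all times. By (F3) the convergence is smooth in the interior. The rest of the flow in $B_1$ has mass tending to zero, so by clearing out it avoids a smaller cylinder. ∎

## 4. Proof of Theorem B

By (F2), each blow-up $\Sigma$ is a limit of rescaled slices $\Gamma_j$ to which Lemma 1 applies with $\kappa=\frac12$. The *edges* of $\Sigma$ are the components left after removing its vertices. Let $N$ bound the number of junctions.

### 4.1 General structure

By (F5), $\Gamma_j$ has no face of small area. So **cores are trees**.

For the same reason, **bounded edges have multiplicity one**. Two adjacent sheets over a bounded edge, joined through the cores at its ends, would enclose a face of area tending to zero. The same is true of two adjacent sheets over a closed edge.

Along a geodesic with unit tangent $\mathbf t$, the quantity
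$$c=(x\wedge\mathbf t)\,e^{-|x|^2/4}$$
is constant [AL]. If $c=0$, the edge is *radial*: it lies on a line through the origin. If $c\ne0$, the edge is bounded, stays away from the origin, and has strictly monotone polar angle. Thus **every multiple edge is unbounded and radial**.

If all edges are radial, Lemma 1(b) shows that the only possible vertex is $0$, so $\Sigma$ is a cone.

Otherwise, orient the non-radial edges counterclockwise. Directions balance at each vertex, so wherever such an edge arrives, another leaves. There are finitely many vertices. Hence **$\Sigma$ contains a simple closed curve $\gamma$, made of non-radial edges, that winds around the origin**.

Since cores are connected, $\gamma$ is a limit of closed curves of bounded length in $\Gamma_j$. These enclose faces, so a face of the original flow collapses. By (F5), $\gamma$ also cannot lie in a closed disc of area less than $c_0$.

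The curve $\gamma$ meets every half-line from the origin, so no edge contains such a half-line. Each unbounded edge is therefore a ray $\{r\omega:r>a\}$ with $a>0$, and all other edges at $a\omega$ are bounded.

Let $m_i$ be the multiplicity at $a\omega$ in the direction obtained by rotating $\omega$ through $i\pi/3$. Balancing says that
$$m_0-m_3=m_2-m_5=m_4-m_1. \tag{2}$$
Hence $m_0\le m_2+m_3\le2$. This proves (ii).

### 4.2 Gaps open near a cone

Suppose a blow-up $C$ is a cone with a multiple half-line. Fix a metric for weak convergence of Radon measures, and let $d$ be the distance to the set of rotations of $C$. Fix $\rho\in(0,1)$ and $R\ge10$ with
$$\pi\rho^2<c_0,\qquad \frac{(N+1)\pi}{R^2/2-1}<\frac\pi6. \tag{3}$$

**Claim.** *There are $\eta>0$ and $\sigma_0$ such that the following holds whenever $\sigma\ge\sigma_0$ and $d(\tilde\Gamma_\sigma)\le\eta$. In $\{\rho\le r\le R\}$, the network consists of disjoint polar graphs $\varphi_i(r)$, within angle $\pi/20$ of the half-lines of a rotation of $C$, counted with multiplicity. Moreover, the positive bounded quantity $I(\sigma)$ defined below satisfies $I'\ge I/40$.*

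*Proof.* It suffices to consider a sequence $\sigma_j\to\infty$ along which $\tilde\Gamma_{\sigma_j}$ converges to a rotation of $C$. Since $x^\perp=0$ on a cone, (F2) and Lemma 1 give $\iint k^2\to0$ locally for the corresponding parabolic rescalings. Lemma 2 and clearing out then give the polar graphs, with smooth convergence, throughout $[\sigma_j-1,\sigma_j+1]$.

Call an arc of $\partial B_r$ between consecutive sheets of the same half-line a *mouth*. Let $W(r,\sigma)>0$ be the total area of the components of $B_r\setminus\tilde\Gamma_\sigma$ adjacent to a mouth.

The topology in $B_r$ is constant on this time interval. We may read it off at a time when $\int_{B_{2R}}k^2\to0$. By Lemma 1, each of these components is bounded by one mouth and a path in the network if $C$ has a vertex. If $C$ is a line, each is bounded by two mouths and two sheets.

For a mouth between $\varphi^-<\varphi^+$, set $w=\varphi^+-\varphi^-$. Let $\vartheta^\pm=\varphi^\pm+\arctan(r\varphi_r^\pm)$ be the tangent angles of its two sheets. Then $W_r=r\sum w$, with the sum over all mouths. On the network part of the boundary of our components, with outer normal $\nu$,
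$$\int\vec k\cdot\nu=\sum(\vartheta^+-\vartheta^-).$$
Indeed, the two sides differ by a multiple of $\pi/3$. This multiple is constant in time, and both sides are small at the time just chosen.

The network moves with normal velocity $\vec k+x^\perp/2$. The divergence theorem therefore gives
$$W_\sigma=W-\tfrac r2W_r+\sum(\vartheta^+-\vartheta^-).$$
By the mean value formula for $\arctan$, we have $\vartheta^+-\vartheta^-=(rw)_r+\beta w_r$, where $\beta\to0$ in $C^1$. Thus
$$W_\sigma=LW+\sum\beta w_r,\qquad L=\partial_r^2-\tfrac r2\partial_r+1 .$$

Let $\zeta=r^2-1-r^4/100$. Its positive roots $r_1<r_2$ are simple and lie in $(1,10)$. Between them, $0\le\zeta\le24$ and
$$L\zeta=1+\frac{r^4-12r^2}{100}\ge0.64\ge\frac{\zeta}{40}.$$
Put $\chi=\zeta e^{-r^2/4}$ and $I=\int_{r_1}^{r_2}W\chi\,dr$. Integration by parts gives
$$I'=\int_{r_1}^{r_2}W\,(L\zeta)\,e^{-r^2/4}dr+|\chi'(r_1)|W(r_1)+|\chi'(r_2)|W(r_2)-\sum\int_{r_1}^{r_2}(\chi\beta)_r\,w\,dr .$$
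Since $w>0$, the last term is bounded in absolute value by $o(1)\int W_r\,dr\le o(1)W(r_2)$. The boundary term at $r_2$ absorbs it, so $I'\ge I/40$. ∎

### 4.3 Conclusion

Since $I$ is bounded, $d(\tilde\Gamma_\sigma)\le\eta$ cannot hold for all large $\sigma$. But $\liminf d(\tilde\Gamma_\sigma)=0$. By continuity, for each $\eta'\in(0,\eta)$ there is a blow-up $\Sigma=\lim\tilde\Gamma_{\sigma_j}$ with $d(\Sigma)=\eta'$.

For every $S$ and large $j$, the Claim applies on $[\sigma_j,\sigma_j+S]$. This forces $I\to0$ on $[\sigma_j,\sigma_j+1]$. So the sheets belonging to each multiple half-line converge to a single multiple edge of $\Sigma$, which is radial.

Suppose $\Sigma$ is not a cone, and take the curve $\gamma$ of §4.1. On a counterclockwise non-radial geodesic, the angle $\psi\in(0,\pi)$ from $x$ to $\mathbf t$ satisfies
$$d\psi=(r^2/2-1)\,d\varphi .$$
A connected part of $\gamma$ in $\{r\ge R\}$ has at most $N+1$ smooth pieces. By (3), it sweeps a polar angle less than $\pi/6$.

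Thus $\gamma$ lies neither in $\{r\ge R\}$ nor in $\bar B_\rho$. It must cross the annulus outward along one sheet and return along another. These sheets are non-radial, so they belong to two different half-lines of multiplicity one. They are therefore more than $\pi/6$ apart, a contradiction.

So $\Sigma$ is a cone. But conical blow-ups have bounded multiplicities and angles in $\frac\pi3\mathbb Z$, so they form finitely many rotation classes. Those outside the class of $C$ form a compact set on which $d$ is bounded below. For small $\eta'$ this is a contradiction. Hence every conical blow-up has multiplicity one.

By (2), such a cone is a standard triod or a union of one, two or three lines. A core is a tree, so one of its junctions carries two consecutive legs, at angle $2\pi/3$. This excludes three lines and proves (i). Note also that the core of a cross consists of exactly two junctions and one edge.

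Finally, suppose all edge lengths stay bounded below. Then neither a cross nor a curve $\gamma$ can occur, so all Gaussian densities at time $T$ are at most $3/2$. By (F4) and (F1), the flow extends. This completes the proof of Theorem B. ∎

## 5. Proof of Theorem A

In this section $(x,y)$ are the coordinates in the plane.

### 5.1 The networks

Both networks are symmetric in both axes. The first looks like this.

```
              . - ~ ~ ~ - .
            /               \
 ----------<                 >----------
            \_______________/
            /               \
 ----------<                 >----------
            \               /
              ' - . _ . - '
```

The segment $[-b,b]\times\{0\}$ is an edge. In the first quadrant, three curves meet at a junction $J=(p,q)$:

- the *link*, from the junction $(b,0)$ to $J$;
- the *arc*, from $J$ to the $y$-axis, which it meets orthogonally;
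- the *leg*, from $J$ to a point $Q$ with abscissa $e$.

Let $h>0$ be small. Initially $J=(1,h)$, and the link is straight with direction $\pi/3$. The arc is circular, has radius $2/\sqrt3$, and leaves $J$ in direction $2\pi/3$.

Define $T$ by letting $\pi T/3$ be the area of the part of the upper central face in the first quadrant. As $h\to0$, $T\to\frac23-\frac{\sqrt3}{2\pi}$. So we may assume $\frac14<T<\frac25$.

**Example I.** The initial leg is horizontal, and $Q=(1/h,h)$ is a fixed endpoint.

**Example II.** The point $Q=(e,0)$ is a junction, joined along the axis to the fixed endpoint $(e(0)+1,0)$. The initial leg is $y=h\,g((e(0)-x)/h)$. Here $g$ is a fixed smooth concave function with $g(0)=0$, $g'(0)=\sqrt3$, and $g=1$ on $[1,\infty)$. Choose $e(0)$, which is of order $1/h$, so that all four faces have equal area.

In each case, let $\Omega$ be the disc centered at $0$ whose boundary contains the endpoints. Let $[0,T_*)$ be the maximal interval of the regular flow. Uniqueness preserves the symmetries, and embeddedness keeps the three curves in their quadrant.

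All faces are quadrilaterals. By (F5), each has area $2\pi\tau/3$, where
$$\tau=T-t.$$
In particular $T_*\le T$.

### 5.2 Angles

With the orientations above, write the directions of the link, arc and leg as $\theta+\pi/3$, $\theta+2\pi/3$ and $\theta$. Then $\theta$ is a real caloric function on their union. It equals $0$ at $(b,0)$ and $\pi/3$ on the $y$-axis. At $Q$ we have $\partial_s\theta=k=0$ in Example I, and $\theta=-\pi/3$ in Example II.

Caloric functions on this union obey the maximum principle. To see this, repeat the computation (1) with $\phi=1$ and $F(f)=\max(-f,0)^3$. There is no boundary term at an end where $f\ge0$, or at a fixed end where $\partial_sf=0$.

It follows that $0\le\theta\le\pi/3$ in Example I and $|\theta|\le\pi/3$ in Example II. In both cases the leg is a graph $y=u(x,t)$ over $[p,e]$ with $|u_x|\le\sqrt3$.

In Example II, $\theta$ attains its minimum at $Q$, so
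$$\dot e=\tfrac2{\sqrt3}\,k(Q)\le0. \tag{4}$$
We may therefore apply the maximum principle on $[0,t_1]$ to $\theta+2x/e(t_1)$, which is nonnegative initially and at the three ends. In both examples we obtain
$$\theta\ge-2x/e(t). \tag{5}$$

### 5.3 The main estimate

Set $\alpha=1/100$. Fix a small absolute constant $\delta>0$, and then take $h$ sufficiently small. We prove that on $[0,T_*)$,
$$2.1\,\tau<p^2<16\,\tau,\qquad q<\delta\sqrt\tau,\qquad \theta>-\delta\ \text{ on the arc and link}. \tag{H}$$
These inequalities hold at $t=0$. It suffices to assume their non-strict versions on $[0,t_1]$ and to prove the strict ones at $t_1$.

Under this assumption, $|dx/dy|\le1$ on the link. The arc is the graph of a nonincreasing function on $[0,p]$, which we also call $u$. Define
$$V(x,t)=\int_0^xu\,dx',\qquad Z=V-\frac\pi3\tau .$$
The area of the central face gives $Z(p,t)=\int_{\rm link}y\,dx$, so
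$$|Z(p,t)|\le q^2/2. \tag{6}$$

On each graph, $u_t=(\arctan u_x)_x$. The function $u$ is continuous at $p$, while $\arctan u_x$ vanishes at $0$ and jumps up by $\pi/3$ at $p$. Therefore
$$V_t=\arctan V_{xx}\quad(0<x<p),\qquad Z_t=\arctan Z_{xx}\quad(p<x<e). \tag{7}$$

**Step 1: a barrier for the gap.** Let
$$\Psi=x^\alpha\big(x^2-(2+4\alpha)\tau\big).$$
Where $x^2\ge2.1\tau$, direct computation gives
$$\tfrac1{35}x^{2+\alpha}\le\Psi\le x^{2+\alpha},\qquad 2x^{1+\alpha}\le\Psi_x\le3x^{1+\alpha},$$
$$0<\Psi_{xx}<\big[(2+\alpha)(1+\alpha)+\alpha(1-\alpha)\big]x^\alpha=(2+4\alpha)x^\alpha=\Psi_t .$$

We claim that $Z<40h\Psi$ on $[p,e]$. This holds initially, when $Z\le hx$ and $x\ge1$. Consider a first point of contact.

- It is not interior, by (7), since $\arctan(40h\Psi_{xx})<40h\Psi_t$.
- It is not at $x=e$, since there $Z_x\le h<40h\Psi_x$.
- At $x=p$, contact would give $q=Z_x\le120hp^{1+\alpha}$. Then (6) would imply $\frac{40}{35}hp^{2+\alpha}\le7200h^2p^{2+2\alpha}$. This is false for small $h$, because $p\le3$.

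Hence
$$Z(x,t)\le40h\,x^{2+\alpha}\qquad(p\le x\le e). \tag{8}$$

**Step 2: the bounds on $\theta$ and $q$.** In Example II, $Z(e,t)$ is half the area of the side face, namely $\pi\tau/3$. So (8) gives
$$e\ge\Big(\frac{\tau}{40h}\Big)^{1/(2+\alpha)},\qquad \frac{\sqrt\tau}{e}\le Kh^{1/3}\tau^{\alpha/5}. \tag{9}$$
These bounds also hold in Example I, where $e=1/h$.

On the arc and link we have $x\le5\sqrt\tau$. By (5) and (9), $\theta\ge-Kh^{1/3}>-\delta$ there.

On the leg, (5) and $\theta\ge-\pi/3$ give $u_x\ge-4x/e$. Also $2p\le e$ by (9). Thus (6) and (8) give
$$pq-\frac{Kp^3}{e}\le\int_p^{2p}u\,dx\le40h(2p)^{2+\alpha}+\frac{q^2}2 .$$
Since $q\le p\le4\sqrt\tau$, it follows that
$$\frac q{\sqrt\tau}\le Kh^{1/3}\tau^{\alpha/5}<\delta. \tag{10}$$

**Step 3: the lower bound on $p$.** Suppose that $p^2=2.1\tau$ at $t_1$. Then $p(t)\ge p(t_1)$ for all $t\le t_1$.

On the arc put $\omega=\pi/3-\theta$, so that $u_x=-\tan\omega$. Initially $\omega=\arcsin(\sqrt3x/2)\le\pi x/3$, by convexity. At all times, $\omega=0$ at $x=0$ and $\omega\le\pi/3+\delta$ at $J$. Both $\omega$ and $x$ solve the heat equation on the arc, so
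$$\omega\le(\pi/3+\delta)\,x/p(t_1).$$
At time $t_1$, (6) now gives
$$\frac\pi3\tau\le V(p)+\frac{q^2}2\le pq+\frac{q^2}2+p^2\int_0^1\xi\tan\big((\tfrac\pi3+\delta)\xi\big)\,d\xi .$$

The Taylor coefficients of $\tan$ are nonnegative, so $\tan(\pi\xi/3)\le\frac\pi3\xi+(\sqrt3-\frac\pi3)\xi^3$ on $[0,1]$. For $\delta=0$ the integral is therefore at most
$$\frac\pi9+\frac{\sqrt3-\pi/3}5<0.49 .$$
We obtain $\pi/3\le2.1\cdot0.49+K\delta=1.029+K\delta$. This is false for small $\delta$.

**Step 4: the upper bound on $p$.** On $0\le x\le\min(p,\pi\sqrt\tau)$, consider
$$\underline V=\frac\pi3\tau\sin z,\qquad z=\frac x{2\sqrt\tau}\in\Big[0,\frac\pi2\Big].$$
For $z>0$,
$$\underline V_t\le-\frac\pi6\sin z<-\frac\pi{12}\sin z=\underline V_{xx}\le\arctan\underline V_{xx}.$$
Initially $V$ is concave on $[0,1]$ and $V(1)\ge\pi T/3$. Since $T>\frac14$, this gives $V\ge\pi Tx/3\ge\underline V$.

By (7), a negative minimum of $V-\underline V$ could therefore occur only at the right boundary. There we would have
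$$0<u\le\underline V_x=\tfrac\pi6\sqrt\tau\cos z .$$
This forces $z<\pi/2$, hence $x=p$, and
$$\frac{q^2}2\le\frac{\pi^2}{72}\tau\cos^2z\le\frac\pi3\tau(1-\sin z).$$
By (6), $V(p)\ge\underline V(p)$, a contradiction. Thus $V\ge\underline V$.

If $p\ge\pi\sqrt\tau$, it follows that $Z(\pi\sqrt\tau)\ge0$. Since $u\ge q$ on the arc,
$$q\,(p-\pi\sqrt\tau)\le Z(p)-Z(\pi\sqrt\tau)\le q^2/2 .$$
So in all cases $p\le\pi\sqrt\tau+q/2<4\sqrt\tau$.

This proves (H), and with it (8)–(10), on $[0,T_*)$.

### 5.4 The singularity

**The flow reaches time $T$.** Suppose $T_*<T$. No face collapses at $T_*$, so by Theorem B every blow-up at that time is a line, triod or cross of multiplicity one.

By (H), (4) and (9), all edges other than the links have length bounded below. The core of a cross would therefore be a single link. But a link shares a junction with its mirror image, which has the same length, so the core would contain both. Thus there is no cross. By (F4) and (F1) the flow extends, a contradiction. Hence $T_*=T$.

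**The blow-up.** By (H), (9) and (10), as $t\to T$,
$$\sqrt{2.1}<p/\sqrt\tau<4,\qquad q/\sqrt\tau\to0,\qquad e/\sqrt\tau\to\infty .$$
By (6) and (8), $\int_p^{R\sqrt\tau}u\,dx=o(\tau)$ for each fixed $R>4$. The legs are uniformly Lipschitz graphs, so after rescaling they converge to the axis.

By Lemma 1, every blow-up at the origin therefore consists of:

- a segment $[-a,a]\times\{0\}$, with $a\ge\sqrt{2.1}$;
- the two complementary rays of the axis, each with multiplicity two;
- two symmetric geodesic arcs joining $(\pm a,0)$, at angle $\pi/3$ to the segment.

The arcs are convex, because the curvature of a non-radial geodesic never vanishes. Subtracting one copy of the axis leaves a symmetric convex shrinking lens, which is unique by [S].

**The cusps.** In Example I, on each compact subinterval of $(0,e]$, $u$ is a positive solution of a uniformly parabolic equation up to time $T$. It converges to a function $u_T$, which is positive by the strong maximum principle. Since $\theta\ge0$, $u_T$ is nondecreasing. By (6) and (8), for $2x\le e$,
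$$x\,u_T(x)\le\int_x^{2x}u_T\le40h(2x)^{2+\alpha}.$$
This proves (I).

**The blow-up rate.** In Example II, $e(t)$ decreases to $0$. Otherwise the same positivity argument would keep the area of the side face bounded below. By (4) and (9),
$$\frac2{\sqrt3}\int_t^T\max|k|\,dt'\ge e(t)\ge c\,(T-t)^{100/201}.$$
This proves (II). ∎

## 6. Proof of Theorem C

The main step is a regularity statement with no assumption on multiplicity. Write $P_r=P((0,0),r)$ and $E(r)=r^{-1}\iint_{P_r}k^2$.

**Proposition 3.** *Given $N$ and $D$, there is $\epsilon>0$ with the following property. Suppose a flow with transitions in $P_1$ has no endpoints, at most $N$ junctions, length ratios at most $D$, and $E(1)\le\epsilon$. Then it has no transition at $(0,0)$.*

*Proof.* At a transition, $\liminf_{r\to0}E(r)>0$. Otherwise, rescale along radii with $E(r)\to0$, and choose slices at times in $(\frac12,1)$ with $\int k^2\to0$. By (F0) they converge to the cross. By Lemma 1 the new edge then shrinks to a point, contradicting its lower bound $c\sqrt t$.

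By iteration, it therefore suffices to find $\epsilon$ such that $E(1)\le\epsilon$ implies $E(r)\le E(1)/2$ for some $r\le1/2$.

Suppose a sequence of flows violates this, with $\delta_j^2=E_j(1)\to0$. By (F0) and Lemma 1, a subsequence converges to a static limit. In some $B_{2\rho}$ this limit is a cone $C$, possibly empty. We obtain a contradiction by proving that, for small $r$,
$$\limsup_jE_j(r)/\delta_j^2\le Kr^2. \tag{11}$$

On the smooth sheets given by Lemma 2, the equation $\partial_tk=\partial_s^2k+k^2\cdot k$ is a linear parabolic equation for $k$ with uniformly smooth coefficients. So $k$ and its derivatives are locally $O(\delta_j)$. This proves (11) if $C$ is empty or a line. Assume from now on that $C$ has a vertex at $0$, with legs in directions $e_1,\dots,e_n$, repeated according to multiplicity.

*Step 1: linearization.* Call a time *good* if $\int k^2\le\sqrt{\delta_j}$. The other times have measure at most $\delta_j^{3/2}$. At good times, Lemma 1(b) describes the network in $B_\rho$. In particular it is connected.

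Measure $\theta$ from $e_1$, modulo $\pi/3$. Rotate each flow by $o(1)$ so that $\theta=0$ on the first leg at radius $\rho$ and time $0$. At good times with $|t|\le\frac12$, connectedness gives
$$|\theta|\le K\delta_j+K\|k\|_{L^2}\quad\text{in }B_\rho. \tag{12}$$
So, along a subsequence, $\theta/\delta_j$ converges on the $i$-th leg to a solution $v_i(\xi,t)$ of the heat equation. The convergence is locally smooth for radii $0<\xi\le\rho$ and times $|t|<\frac12$.

We have $\partial_\xi v_i\in L^2$. Connectedness in $B_\xi$ and the Cauchy–Schwarz inequality give
$$\int|v_i(\xi,t)-v_l(\xi,t)|^2dt\le D\xi .$$
Thus the differences $v_i-v_l$ have zero trace at $\xi=0$.

Now apply (1) to the single-valued function $F=\frac16\sin6\theta$, with a radial test function $\phi$ supported in $B_\rho\times(-\frac12,\frac12)$:
$$\iint F\phi_t-\partial_sF\,\partial_s\phi=-\iint F\,\big(\nabla\phi\cdot\vec k+35\phi k^2\big).$$
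The right side is $o(\delta_j)$, because $\iint F^2\to0$ and $\iint k^2=\delta_j^2$.

Divide by $\delta_j$. By (12), the bound on the measure of the remaining times, and $|\partial_sF|\le|k|$, the disc $B_\xi$ contributes $O(\sqrt\xi)+o(1)$ to the left side. Let $j\to\infty$ and then $\xi\to0$. This shows that $\sum v_i$ satisfies the Neumann condition weakly at $\xi=0$.

By even reflection of the sum and odd reflection of the differences, all the $v_i$ are smooth up to $\xi=0$, and they agree there. After a further rotation by $O(\delta_j)$, we may assume $v_i(0,0)=0$. Then
$$|v_i|\le Kr,\quad|\partial_\xi v_i|\le K\qquad(\xi\le2r,\ |t|\le2r^2). \tag{13}$$

*Step 2: calibration.* Choose a cutoff $0\le\phi\le1$, equal to one on $B_r$ and supported in $B_{2r}$, with $|\nabla\phi|\le K/r$. Choose it to depend only on $x\cdot e_i$ near the $i$-th half-line of $C$.

At a good time, the tangent of each oriented edge is close to a unique vector $e$ obtained by rotating $e_1$ through a multiple of $\pi/3$. On that edge, $\cos\theta\,ds=d(x\cdot e)$. The three outgoing vectors $e$ at a junction sum to zero. Integration by parts therefore gives
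$$\int\phi\cos\theta=-\sum_i\int_{\text{leg }i}(x\cdot e_i)\,d\phi .$$
By the choice of $\phi$, this number is the same at all good times.

Take good times $t_1\in(-2r^2,-r^2)$ and $t_2\in(r^2,2r^2)$. On the legs, $|\nabla\phi\cdot\vec k|\le|\nabla\phi||\theta||k|$. So (1) with $F=1$ yields
$$\int_{t_1}^{t_2}\!\!\int\phi k^2\le\int_{\Gamma_{t_1}}\phi(1-\cos\theta)+\int_{t_1}^{t_2}\!\!\int|\nabla\phi|\,|\theta|\,|k| .$$

Choose $t_1$ with $\int k^2\le\delta_j^2/r^2$. For fixed $r$, the functions $\theta/\delta_j$ are then uniformly Hölder along $\Gamma_{t_1}$. So (13) gives $|\theta|\le(Kr+o(1))\delta_j$ on all of $\Gamma_{t_1}\cap B_{2r}$, including the core. The last integral involves only the annulus $B_{2r}\setminus B_r$, where the convergence is smooth.

By (13), both terms on the right are at most $(Kr^3+o(1))\delta_j^2$. This proves (11). ∎

*Proof of Theorem C.* If $T=\infty$, then $\int_0^\infty\!\int k^2$ is at most the initial length. Proposition 3, applied at a fixed small scale, excludes transitions at late times.

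Now let $T<\infty$, with the face areas bounded below, and suppose that transitions $X_j$ converge to $(x_0,T)$. The argument of §4.1 shows that every blow-up there is a cone, since a curve $\gamma$ would force a face to collapse.

Hence the parabolic rescalings have $\iint k^2\to0$ locally at negative times. By Proposition 3, for each $R$ the flow $\tilde\Gamma_\sigma$ has no transition in $B_R$ once $\sigma$ is large. Sections 4.2 and 4.3 now apply unchanged, so every blow-up has multiplicity one.

Rescale about $(x_0,T)$ so that $X_j$ lies at parabolic distance one from the origin, and pass to a limit point $(x,t)$. We have just excluded $t<0$. So $t=0$ and $x\ne0$. At this point the static limit has Gaussian density at most one. But each transition has density two, which contradicts upper semicontinuity.

Finally, consider a tree. Mantegazza, Novaga and Pluda [MNP2, Theorems 1.1 and 1.2] proved that, if M1 holds, its curvature stays bounded up to a singular time. They also proved that the only singularities are collapses of isolated inner edges to four-points and collapses of boundary edges to endpoints. Theorem B supplies their hypothesis.

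If no boundary edge collapses, [INS] restarts the flow as a tree through standard transitions. By what we have proved, this happens only finitely often. ∎

## 7. What remains open

We do not prove that the flow can be restarted from the cusps of Theorem A. Nor do we exclude the accumulation of transitions at a time when a face collapses. In our examples several faces collapse simultaneously, so M1 may still hold for generic initial networks.
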